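\documentclass[english]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage[shortlabels]{enumitem}
\setlist[enumerate]{label=\rm{(\arabic*)}}
\usepackage[colorlinks,linktocpage,citecolor=blue,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\p}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Pic}{Pic}

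\title{Rational and irrational threefolds in smooth proper families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that rationality is not a deformation invariant of smooth proper complex algebraic spaces of dimension three. We give two smooth proper families over a connected curve, each with exactly one rational fibre. In the first, the fibres are small resolutions of quartic double solids, and the very general one is not stably rational. In the second, all the fibres but one are birational to birationally rigid conic bundles, and so are not even ruled.

The irrational fibres are non-projective Moishezon manifolds. The corresponding question for projective families is not settled here.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The ground field is $\C$ throughout. In a smooth proper family of curves or surfaces over a connected base, either every fibre is rational or none is. For curves one looks at the genus. For surfaces one uses Castelnuovo's criterion, together with the invariance of the irregularity and of the plurigenera.

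One half of this statement survives in all dimensions: a smooth specialisation of smooth rational varieties is rational. This is due to Timmerscheidt \cite{Tim82} and de Fernex and Fusi \cite{dFF13} for threefolds, and to Kontsevich and Tschinkel \cite{KT19} in general, after the work of Nicaise and Shinder \cite{NS19} on stable rationality. The other half fails in each dimension $\ge 4$, since Hassett, Pirutka and Tschinkel \cite{HPT18} found a smooth projective family of fourfolds with some rational fibres and whose very general fibre is not stably rational.

This leaves the case of dimension $3$:
\begin{center}
\emph{Can a smooth proper family of threefolds, over a connected base,\\ have both rational and irrational fibres?}
\end{center}
The closest result that we know of is due to Hassett, Kresch and Tschinkel \cite{HKT23}, who showed that \emph{stable} rationality can vary in a smooth projective family of threefolds. Their stably rational fibres come from the construction of \cite{BCSS85}, which does not produce rational threefolds. In another direction, a Moishezon twistor space can have small deformations that are not algebraic at all \cite{Cam91,LP92}. This says nothing about algebraic families.

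We answer the question for proper algebraic spaces. By \cite{Art70}, a smooth proper algebraic space is the same as a compact Moishezon manifold, that is, a compact complex manifold bimeromorphic to a projective one. Our main result concerns \emph{quartic double solids}, the double covers of $\p^3$ branched along a quartic surface.

\begin{theoremA}\label{Thm:DoubleSolid}
Let $Y$ be a general quartic double solid with three nodes. There are a smooth connected curve $C$, two points $c_0,c_1\in C$ and a smooth proper morphism of algebraic spaces $X\to C$, whose fibres are threefolds, with the following properties:
\begin{enumerate}
\item\label{A1} The fibre $X_{c_0}$ is rational.
\item\label{A2} For each $c\neq c_0$, the fibre $X_c$ is irrational. It is a small resolution of a quartic double solid with three nodes, which is $Y$ when $c=c_1$.
\item\label{A3} If $Y$ is very general, then $X_c$ is stably rational for at most countably many $c\in C$.
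\end{enumerate}
\end{theoremA}

To prove Theorem~\ref{Thm:DoubleSolid}, we let the three nodes collide, as the vertices of a shrinking triangle. In the limit they form a single singular point, with local equation $xy=uv(u+v)$. Two things happen at this point. Its tangent cone is a union of two hyperplanes, and this makes the double solid rational (Lemma~\ref{Lem:SolidRational}). On the other hand, the three sides of the triangle stay smooth and distinct, and this allows us to resolve all the fibres at once (Lemma~\ref{Lem:SolidSplit} and Proposition~\ref{Prop:Gluing}).

Replacing the triangle with ten lines, we obtain deformations that are much further from being rational. The notion of birational rigidity is recalled in Section~\ref{Sec:Sarkisov}.

\begin{theoremA}\label{Thm:Rigid}
There are a smooth connected curve $C$, a point $c_0\in C$ and a smooth proper morphism of algebraic spaces $X\to C$, whose fibres are threefolds, with the following properties:
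\begin{enumerate}
\item\label{B1} The fibre $X_{c_0}$ is rational.
\item\label{B2} For each $c\neq c_0$, the fibre $X_c$ is birational to a birationally rigid conic bundle.
\item\label{B3} For each $c\neq c_0$, the fibre $X_c$ is not ruled, and $\Bir(X_c)$ contains no non-trivial connected linear algebraic subgroup.
\end{enumerate}
\end{theoremA}

The simultaneous resolution is constructed in Section~\ref{Sec:Resolution}, and the two theorems are proved in Sections~\ref{Sec:Solids} and~\ref{Sec:Conic}. The tools are classical. The small resolution of $xy=f_1\cdots f_n$ goes back to Atiyah \cite{Ati58} and Brieskorn \cite{Bri66} (see also \cite{Kat91}), and the use of algebraic spaces to globalise such resolutions to Artin \cite{Art74}. Friedman \cite{Fri86} showed that a small resolution of a threefold double point can be deformed locally to small resolutions of nodes. The irrationality of the general fibres is taken from Cheltsov, Przyjalkowski and Shramov \cite{CPS19}, Voisin \cite{Voi15} and Sarkisov \cite{Sar80,Sar82}. What we add is that a collision of nodes can turn these irrational threefolds into rational ones, while their small resolutions stay in one smooth family.

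The irrational fibres of our families are not schemes (Remarks~\ref{Rem:SolidNotScheme} and~\ref{Rem:ConicNotScheme}), so we do not answer the question for projective families, or for proper families of schemes. The answer could be different there. In particular, the recent obstructions to rationality of \cite{KKPY25}, applied to conic bundles in \cite{CKPZ26}, are built from Gromov--Witten invariants, which are constant in smooth projective families. Theorems~\ref{Thm:DoubleSolid} and~\ref{Thm:Rigid} show that a proof of invariance in the projective case has to use more than smoothness and properness.

\section{Preliminaries}

A \emph{threefold} is an integral separated algebraic space of finite type and of dimension $3$. It contains a dense open subscheme, and its birational properties are those of this subscheme. It is \emph{ruled} if it is birational to the product of a surface with $\p^1$. Points are closed points.

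Let $Y$ be a projective threefold with finitely many singular points. A \emph{small resolution} of $Y$ is a proper morphism $X\to Y$ from a smooth threefold, which is an isomorphism over the smooth locus of $Y$ and whose fibres have dimension at most $1$.

\subsection{Nodal quartic double solids}
A quartic form $F$ in four variables defines the double solid $\{w^2=F\}\subset \p(1,1,1,1,2)$. Its singular points correspond to those of the surface $\{F=0\}\subset\p^3$, and nodes (ordinary double points) correspond to nodes.

We take coordinates $[s_1:s_2:s_3:z]$ on $\p^3$, and denote by $\LL$ the vector space of quartic forms that are singular at
\[[1:0:0:0],\qquad [0:1:0:0],\qquad [0:0:1:0].\]
It is spanned by the monomials of degree $4$ in which every $s_i$ has exponent at most $2$. The three points are the only base points of $\LL$, and at each of them every quadratic form occurs as a leading term. By Bertini's theorem, there is a dense open subset $\LL^\circ\subset\LL$ of quartics having three nodes and no other singular point. In Theorem~\ref{Thm:DoubleSolid}, the words general and very general refer to $\LL^\circ$.

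\begin{theorem}[\cite{CPS19}]\label{Thm:CPS}
A quartic double solid whose singular locus consists of at most six nodes is irrational.
\end{theorem}

Voisin proved that a very general quartic double solid with $k\le 7$ nodes is not stably rational. We need the case $k=3$.

\begin{theorem}[\cite{Voi15}]\label{Thm:Voisin}
There is a countable union $N\subset \LL^\circ$ of proper closed subsets such that, for each $F\in\LL^\circ\setminus N$, the double solid $w^2=F$ is not stably rational.
\end{theorem}

\subsection{Birationally rigid conic bundles}\label{Sec:Sarkisov}
A \emph{standard conic bundle} is a flat morphism $Z\to S$ from a smooth projective threefold to a smooth projective surface, whose fibres are plane conics, and such that the preimage of each irreducible curve is irreducible. The last condition means that the relative Picard number is $1$. The \emph{discriminant} $\Delta\subset S$ is the reduced curve over which the fibres are singular.

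We say that $Z\to S$ is \emph{birationally rigid} if, for each Mori fibre space $Z'\to S'$, each birational map $Z\dashrightarrow Z'$ lies over a birational map $S\dashrightarrow S'$. The following criterion is due to Sarkisov \cite{Sar80,Sar82}. See \cite[Section~4]{Cor00} and \cite{Pro18} for its formulation in terms of Mori fibre spaces.

\begin{theorem}\label{Thm:Sarkisov}
Let $Z\to S$ be a standard conic bundle over a rational surface, with discriminant $\Delta$. If $\lvert 4K_S+\Delta\rvert\neq\emptyset$, then $Z\to S$ is birationally rigid.
\end{theorem}

\subsection{The hypersurface $xy=a_1\cdots a_n$}
For $n\ge 1$, we write
\[T=\{xy=a_1\cdots a_n\}\subset\A^{n+2}.\]
Its singular points are those where $x$, $y$ and at least two of the $a_j$ vanish. The following resolution is well known. We give the proof because we will use its charts.

\begin{lemma}\label{Lem:Toric}
There is a projective morphism $\widetilde T\to T$ such that:
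\begin{enumerate}
\item\label{Toric1} The variety $\widetilde T$ is covered by open subsets $U_1,\ldots,U_n$, where $U_i$ is an affine space with coordinates $x_i$, $y_i$ and $a_j$ for $j\neq i$, and $U_i\to T$ is given by
\[x=x_i\prod_{j<i}a_j,\qquad y=y_i\prod_{j>i}a_j,\qquad a_i=x_iy_i.\]
\item\label{Toric2} The morphism is an isomorphism over the smooth locus of $T$, and its fibres have dimension at most $1$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $0\le j\le n$, consider the rational function
\[\varphi_j=\frac{x}{a_1\cdots a_j}=\frac{a_{j+1}\cdots a_n}{y}\]
on $T$. Let $\widetilde T\subset T\times(\p^1)^{n-1}$ be the closure of the graph of $(\varphi_1,\ldots,\varphi_{n-1})$. As $\varphi_0=x$ and $\varphi_n=1/y$, each of $\varphi_0,\ldots,\varphi_n$ is a morphism $\widetilde T\to\p^1$. Moreover, $\varphi_0$ never takes the value $\infty$ and $\varphi_n$ never takes the value $0$.

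\ref{Toric1}: We set $U_i=\{\varphi_{i-1}\neq\infty,\ \varphi_i\neq 0\}$. A point of $\widetilde T$ belongs to $U_i$ for the largest $i\le n$ such that $\varphi_{i-1}$ is finite at this point, so the $U_i$ cover $\widetilde T$. The functions $x_i=\varphi_{i-1}$ and $y_i=1/\varphi_i$ are regular on $U_i$. They satisfy the three equalities of the statement, as well as
\[\varphi_j=x_ia_{j+1}\cdots a_{i-1}\ \text{ for } j<i,\qquad 1/\varphi_j=y_ia_{i+1}\cdots a_j\ \text{ for } j\ge i.\]
These formulas define an inverse to the morphism $U_i\to\A^{n+1}$ given by $x_i$, $y_i$ and the $a_j$ with $j\ne i$.

\ref{Toric2}: At a smooth point of $T$, either $x\neq 0$, or $y\neq 0$, or at most one of $a_1,\ldots,a_n$ vanishes. In each case and for each $j$, one of the two expressions for $\varphi_j$ defines a morphism to $\p^1$ near the point. Finally, on the intersection of a fibre with $U_i$, the functions $x_iy_i$ and $a_j$ for $j\neq i$ are constant, so this intersection has dimension at most $1$.
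\end{proof}

\section{Existence of a simultaneous small resolution}\label{Sec:Resolution}

In this section, $B$ is a smooth irreducible variety and $\pi\colon \mathcal{Y}\to B$ is a flat projective morphism whose fibres $Y_b$ are connected and of pure dimension $3$. We denote by $\Sigma\subset\mathcal{Y}$ the closed subset where $\pi$ is not smooth.

\subsection{Split points and their local resolution}

\begin{definition}\label{Def:Split}
A point $p\in Y_b$ is a \emph{split point} of $\pi$ if it has an \'etale neighbourhood in $\mathcal{Y}$ that is isomorphic over $B$ to a pointed hypersurface
\[p'\in V=\{xy=f_1\cdots f_n\}\subset A,\]
where:
\begin{enumerate}
\item The morphism $A\to B$ is smooth of relative dimension $4$, and $x,y,f_1,\ldots,f_n$ are regular functions on $A$ that vanish at $p'$.
\item\label{Split2} The cotangent space of the fibre $A_b$ at $p'$ has a decomposition $\C\,dx\oplus\C\,dy\oplus W$, with $\dim W=2$, such that $df_i\in W\setminus\{0\}$ for each $i$.
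\end{enumerate}
\end{definition}

This is a condition on the family and not only on the fibre: the factorisation has to extend to the neighbouring fibres.

\begin{lemma}\label{Lem:Local}
In the situation of Definition~\ref{Def:Split}, and after shrinking $V$ around $p'$, there is a projective morphism $\widetilde V\to V$ such that:
\begin{enumerate}
\item\label{Local1} It is an isomorphism over the open set where $V\to B$ is smooth, and its fibres have dimension at most $1$.
\item\label{Local2} The composition $\widetilde V\to B$ is smooth of relative dimension $3$.
\end{enumerate}
\end{lemma}

\begin{proof}
The functions $x,y,f_1,\ldots,f_n$ define a morphism $V\to T$, and we set $\widetilde V=V\times_T\widetilde T$.

\ref{Local1}: If a point of $V$ is sent to a singular point of $T$, then the differential of $xy-f_1\cdots f_n$ vanishes there, so $V\to B$ is not smooth at this point. The assertion therefore follows from Lemma~\ref{Lem:Toric}\ref{Toric2}.

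\ref{Local2}: By Lemma~\ref{Lem:Toric}\ref{Toric1}, the chart $V\times_TU_i$ is the closed subscheme of $A\times\A^2$ defined by the three functions
\[x-x_i\prod_{j<i}f_j,\qquad y-y_i\prod_{j>i}f_j,\qquad f_i-x_iy_i,\]
where $x_i,y_i$ are the coordinates of $\A^2$. Take a point of this chart lying over $p'$, and consider the differentials of the three functions on $A_b\times\A^2$ at this point. Modulo $dx_i$ and $dy_i$, the first belongs to $dx+W$, the second belongs to $dy+W$, and the third is $df_i\in W\setminus\{0\}$. They are thus linearly independent.

By the Jacobian criterion, $\widetilde V\to B$ is smooth of relative dimension $3$ on an open set containing the fibre over $p'$. As $\widetilde V\to V$ is proper, this open set contains the preimage of a neighbourhood of $p'$.
\end{proof}

\subsection{Gluing the local resolutions}
The resolution $\widetilde V$ depends on the order of the $f_i$ and on the order of $x$ and $y$, and these choices only make sense on an \'etale neighbourhood. This is why we obtain algebraic spaces.

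\begin{proposition}\label{Prop:Gluing}
Let $b_0\in B$. Assume that $Y_{b_0}$ has exactly one singular point $p$, and that $p$ is a split point of $\pi$. Then there are a connected affine \'etale neighbourhood $(B',b_0')\to(B,b_0)$ and a proper morphism of algebraic spaces $X\to\mathcal{Y}\times_BB'$ such that:
\begin{enumerate}
\item The morphism $X\to B'$ is smooth and proper.
\item For each $b'\in B'$, with image $b\in B$, the fibre $Y_b$ is a normal threefold with finitely many singular points, and $X_{b'}\to Y_b$ is a small resolution.
\end{enumerate}
\end{proposition}

\begin{proof}
We will replace $B$ several times with an \'etale neighbourhood of $b_0$, without changing the notation. Let $V\to\mathcal{Y}$ and $\widetilde V\to V$ be as in Lemma~\ref{Lem:Local}.

We first arrange that $V\to\mathcal{Y}$ is an isomorphism over $\Sigma$. The morphism $\Sigma\to B$ is proper, and its fibre over $b_0$ is the point $p$. After shrinking $B$, it is therefore finite. Let $B^h$ be the spectrum of the henselisation of $\OO_{B,b_0}$. Then $\Sigma\times_BB^h$ is the spectrum of a henselian local ring with residue field $\C$. Over this scheme, the \'etale morphism $V\times_{\mathcal{Y}}\Sigma\to\Sigma$ has a section through $p'$. The section is already defined over an \'etale neighbourhood of $b_0$, so we may assume that we have a section
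\[\sigma\colon\Sigma\to V\times_{\mathcal{Y}}\Sigma.\]
A section of an \'etale morphism is an open immersion. Hence the complement of $\sigma(\Sigma)$ in $V\times_{\mathcal{Y}}\Sigma$ is closed in $V$. After removing it, $V\times_{\mathcal{Y}}\Sigma\to\Sigma$ is an isomorphism. We may also assume that $B$ is affine and connected.

We now glue. Write $\mathcal{Y}^\circ=\mathcal{Y}\setminus\Sigma$, and consider
\[P=V\sqcup\mathcal{Y}^\circ,\qquad \widetilde P=\widetilde V\sqcup\mathcal{Y}^\circ.\]
The morphism $P\to\mathcal{Y}$ is an \'etale cover and is an isomorphism over $\Sigma$. So $P\times_{\mathcal{Y}}P$ is the union of two open subschemes, the diagonal and the preimage of $\mathcal{Y}^\circ$. We compare the two pull-backs of $\widetilde P\to P$ to $P\times_{\mathcal{Y}}P$. Over the diagonal they coincide. Over the preimage of $\mathcal{Y}^\circ$, both map isomorphically to the base by Lemma~\ref{Lem:Local}\ref{Local1}, so there is a unique isomorphism between them. By uniqueness, these two identifications agree on the overlap. They satisfy the cocycle condition, since $P\times_{\mathcal{Y}}P\times_{\mathcal{Y}}P$ is in the same way the union of the small diagonal and of the preimage of $\mathcal{Y}^\circ$.

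This descent datum is an \'etale equivalence relation on the scheme $\widetilde P$. Its quotient is an algebraic space $X$ over $\mathcal{Y}$ with $X\times_{\mathcal{Y}}P\simeq\widetilde P$. The morphism $X\to\mathcal{Y}$ is proper, is an isomorphism over $\mathcal{Y}^\circ$ and has fibres of dimension at most $1$, as these properties can be checked on the \'etale cover $P$. In particular, $X\to B$ is proper. It is smooth of relative dimension $3$, because $\widetilde P\to X$ is an \'etale cover and $\widetilde P\to B$ is smooth of relative dimension $3$.

Finally, each fibre $Y_b$ has finitely many singular points, all of which are hypersurface singularities. It is thus normal, and irreducible since it is connected. The preimage in $X_b$ of its singular locus has dimension at most $1$, whereas $X_b$ has pure dimension $3$. So $X_b$ is irreducible, and is a small resolution of $Y_b$.
\end{proof}

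\begin{corollary}\label{Cor:Curve}
Let $b_0\in B$ be as in Proposition~\ref{Prop:Gluing}, and let $U\subset B\setminus\{b_0\}$ be a dense open subset. There is a dense open subset $U'\subset U$ such that, for each $b_1\in U'$, one can find a smooth connected curve $C$, points $c_0,c_1\in C$, a morphism $\gamma\colon C\to B$ and a smooth proper morphism of algebraic spaces $X\to C$ satisfying:
\begin{enumerate}
\item $\gamma(c_0)=b_0$, $\gamma(c_1)=b_1$ and $\gamma(C\setminus\{c_0\})\subset U$.
\item For each $c\in C$, the fibre $X_c$ is a small resolution of $Y_{\gamma(c)}$.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $B'\to B$ be given by Proposition~\ref{Prop:Gluing}, and let $U'$ be the intersection of its image with $U$. Choose a point $b_1'\in B'$ over $b_1$. As $B'$ is an irreducible affine variety, it contains an irreducible curve through $b_0'$ and $b_1'$. We take its normalisation $C$ and points $c_0,c_1$ over $b_0',b_1'$. Only finitely many points of $C$ are sent outside $U$, and we remove all of them except $c_0$. It remains to pull back the family of Proposition~\ref{Prop:Gluing} to $C$.
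\end{proof}

The next standard fact is only used to explain why our families are not projective.

\begin{lemma}\label{Lem:NotScheme}
Let $Y$ be a normal $\Q$-factorial projective threefold whose singular locus is finite and non-empty. Then no small resolution $X\to Y$ is a scheme.
\end{lemma}

\begin{proof}
By Zariski's main theorem, $X\to Y$ contracts an irreducible curve $\Gamma$. If $X$ were a scheme, an affine neighbourhood of a point of $\Gamma$ would provide a prime divisor $D\subset X$ that meets $\Gamma$ without containing it, so $D\cdot\Gamma>0$. But $X\to Y$ contracts no divisor and $Y$ is $\Q$-factorial, so a multiple of $D$ is the pull-back of a Cartier divisor. This gives $D\cdot\Gamma=0$.
\end{proof}

\section{Quartic double solids with three colliding nodes}\label{Sec:Solids}

\subsection{The family of quartics}
We take coordinates $[u:v:z:h]$ on $\p^3$ and write $o=[0:0:0:1]$. For $t\in\C$, we set
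\[\ell_1=u,\qquad \ell_2=v,\qquad \ell_3=u+v+th,\]
and
\[q_1=\ell_2\ell_3,\qquad q_2=\ell_1\ell_3,\qquad q_3=\ell_1\ell_2,\qquad m=\ell_1\ell_2\ell_3.\]
The forms $\ell_i$ define three lines in the plane $z=0$. They form a triangle if $t\neq0$, and all pass through $o$ if $t=0$. We will use the relations
\begin{equation}\label{Eq:qq}
q_iq_j=m\,\ell_k\qquad\text{for }\{i,j,k\}=\{1,2,3\}.
\end{equation}

Let $B$ be the affine space of tuples $b=(t,G,L_1,L_2,L_3,M,\kappa_1,\kappa_2,\kappa_3)$, where $t$ and the $\kappa_i$ are scalars, $G$ is a quadratic form, and $L_1,L_2,L_3,M$ are linear forms in $u,v,z,h$. To such a tuple we associate the quartic form
\begin{equation}\label{Eq:Quartic}
F_b=Gz^2+2z\sum_{i=1}^3L_iq_i+\sum_{i=1}^3\kappa_iq_i^2+Mm.
\end{equation}
The equation $w^2=F_b$ defines a finite flat double cover $\mathcal{Y}$ of $\p^3\times B$, and the projection $\pi\colon\mathcal{Y}\to B$ is as in Section~\ref{Sec:Resolution}.

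When $t\ne0$, the forms $s_i=\ell_i$ and $z$ are coordinates on $\p^3$. We denote by $\psi(b)$ the form $F_b$ written in these coordinates.

\begin{lemma}\label{Lem:Surjective}
The map $\psi$ is a surjective morphism $B\setminus\{t=0\}\to\LL$.
\end{lemma}

\begin{proof}
It is a morphism because $h=(s_3-s_1-s_2)/t$. Each term of \eqref{Eq:Quartic} has degree at most $2$ in each $s_i$, so $\psi(b)\in\LL$. For fixed $t$, the map is linear in the other parameters, so it suffices to obtain each monomial of $\LL$. A monomial divisible by $z^2$ has the form $Gz^2$. A monomial of degree $1$ in $z$ involves at least two of the $s_i$, and has the form $zL_iq_i$. The monomials without $z$ are the $q_i^2$ and the $s_im$.
\end{proof}

\subsection{The special fibre}
When $t=0$, the linear system \eqref{Eq:Quartic} contains the forms $Gz^2$ and $q_i^2$, whose only common zero is $o$. All its members are singular at $o$. By Bertini's theorem, we can fix a point $b_0\in B$ at which
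\[t=0,\qquad G(0,0,0,1)\neq0,\qquad M(0,0,0,1)\neq0,\]
and such that $o$ is the only singular point of $\{F_{b_0}=0\}$. Then $Y_{b_0}$ has exactly one singular point $p$, lying over $o$. In particular, it is normal and irreducible.

\begin{lemma}\label{Lem:SolidRational}
The threefold $Y_{b_0}$ is rational.
\end{lemma}

\begin{proof}
Since $t=0$, the forms $q_i$ and $m$ do not involve $h$. Choosing a square root $\delta$ of $G(0,0,0,1)$, we thus have
\[F_{b_0}=\delta^2z^2h^2+R_3h+R_4,\]
where $R_3,R_4\in\C[u,v,z]$ are homogeneous of degree $3$ and $4$. After the change of coordinates $w=w'+\delta zh$, the equation of $Y_{b_0}$ becomes
\[(2\delta zw'-R_3)\,h=R_4-w'^2.\]
This irreducible equation has degree $1$ in $h$. So the projection that forgets $h$ is a birational map from $Y_{b_0}$ to the weighted projective space $\p(1,1,1,2)$ with coordinates $u,v,z,w'$.
\end{proof}

\begin{lemma}\label{Lem:SolidSplit}
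The point $p$ is a split point of $\pi\colon\mathcal{Y}\to B$.
\end{lemma}

\begin{proof}
In the chart $h=1$, the variety $\mathcal{Y}$ is the hypersurface $w^2=F$ in $\A^4\times B$, where $\A^4$ has coordinates $u,v,z,w$ and $F$ is given by \eqref{Eq:Quartic}. Let $R$ be the henselisation of the local ring of $\A^4\times B$ at $p=(0,b_0)$. The functions $\ell_i$ belong to the maximal ideal of $R$, while $G$ and $M$ are units.

We first complete the square. Choose $g\in R$ with $g^2=G$, and set
\[\Lambda=\sum_iL_iq_i,\qquad \zeta=gz+\frac{\Lambda}{g}.\]
Then $F=\zeta^2+f$, where $f=Mm+\sum_i\kappa_iq_i^2-\Lambda^2/G$. In what follows, $k$ denotes the third index in a sum over $i<j$. By \eqref{Eq:qq}, we have
\[\Lambda^2=\sum_iL_i^2q_i^2+2m\sum_{i<j}L_iL_j\ell_k.\]
Therefore
\[f=e\Bigl(m+\sum_ia_iq_i^2\Bigr),\]
where
\[e=M-\frac2G\sum_{i<j}L_iL_j\ell_k\in R^*,\qquad a_i=\frac1e\Bigl(\kappa_i-\frac{L_i^2}{G}\Bigr)\in R.\]

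We now factor $f$. For each $\lambda\in R$, expanding and using \eqref{Eq:qq} again gives
\[\prod_{i=1}^3(\ell_i+\lambda a_iq_i)=\Bigl(1+\lambda^2\sum_{i<j}a_ia_j\ell_k^2+\lambda^3a_1a_2a_3m\Bigr)m+\lambda\sum_ia_iq_i^2.\]
The equation
\[\lambda=1+\lambda^2\sum_{i<j}a_ia_j\ell_k^2+\lambda^3a_1a_2a_3m\]
reduces to $\lambda=1$ modulo the maximal ideal. By Hensel's lemma, it has a solution $\lambda\in R^*$. For this solution, the product above is equal to $\lambda f/e$. We obtain
\[w^2-F=xy-f_1f_2f_3,\]
with $x=w-\zeta$, $y=w+\zeta$ and
\[f_1=\frac e\lambda(\ell_1+\lambda a_1q_1),\qquad f_2=\ell_2+\lambda a_2q_2,\qquad f_3=\ell_3+\lambda a_3q_3.\]
These five functions vanish at $p$. They are defined, and the identity holds, on some \'etale neighbourhood $A$ of $p$ in $\A^4\times B$.

It remains to check Definition~\ref{Def:Split}\ref{Split2}. Each $q_i$ lies in the square of the maximal ideal. So, in the cotangent space of $\A^4\times\{b_0\}$ at $p$, we have $d\zeta=g(p)\,dz$, and $dx,dy$ span the same plane as $dw,dz$. The differentials $df_1,df_2,df_3$ are non-zero multiples of $du$, $dv$ and $du+dv$. We can thus take $W=\C\,du\oplus\C\,dv$.
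\end{proof}

\subsection{The general fibre and the proof of Theorem~\ref{Thm:DoubleSolid}}

\begin{proof}[Proof of Theorem~\ref{Thm:DoubleSolid}]
By Lemma~\ref{Lem:SolidSplit}, we can apply Corollary~\ref{Cor:Curve} to $b_0$ and to the dense open set $U=\psi^{-1}(\LL^\circ)$. We obtain a dense open subset $U'\subset U$. By Lemma~\ref{Lem:Surjective} and Chevalley's theorem, $\psi(U')$ contains a dense open subset of $\LL^\circ$. A general double solid $Y$ with three nodes is therefore defined by a form $\psi(b_1)$ with $b_1\in U'$. Let $\gamma\colon C\to B$ and $X\to C$ be given by Corollary~\ref{Cor:Curve} for this point.

\ref{A1}: The fibre $X_{c_0}$ is birational to $Y_{b_0}$, which is rational by Lemma~\ref{Lem:SolidRational}.

\ref{A2}: If $c\neq c_0$, then $\gamma(c)\in U$. So $X_c$ is a small resolution of a quartic double solid with three nodes, which is irrational by Theorem~\ref{Thm:CPS}. For $c=c_1$, this double solid is $Y_{b_1}\simeq Y$.

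\ref{A3}: If $Y$ is very general, then $\psi(b_1)$ does not belong to the set $N$ of Theorem~\ref{Thm:Voisin}. The preimage of $N$ in $C\setminus\{c_0\}$ is then a countable union of closed subsets that do not contain $c_1$, and is thus countable. For every other $c\neq c_0$, the fibre $X_c$ is not stably rational.
\end{proof}

\begin{remark}\label{Rem:SolidNotScheme}
By a theorem of Clemens \cite{Cle83}, a nodal quartic double solid is $\Q$-factorial if its nodes impose independent conditions on the quadrics of $\p^3$. This holds for three points. By Lemma~\ref{Lem:NotScheme}, the fibres $X_c$ with $c\neq c_0$ are not schemes.
\end{remark}

\section{Conic bundles associated with line arrangements}\label{Sec:Conic}

\subsection{Diagonal conic bundles}
Let $S$ be a smooth projective surface, let $\mathcal{A}$ and $\mathcal{B}$ be line bundles on $S$, and let $\alpha$ and $\beta$ be non-zero sections of $\mathcal{A}^{\otimes2}$ and $\mathcal{B}^{\otimes 2}$. We denote by $Z(\alpha,\beta)$ the hypersurface
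\[x^2=\alpha y^2+\beta z^2\]
in the $\p^2$-bundle of lines in $\OO_S\oplus\mathcal{A}^{-1}\oplus\mathcal{B}^{-1}$. As the coefficient of $x^2$ is $1$, it is flat over $S$. Its fibres are conics, which are singular exactly where $\alpha\beta=0$.

\begin{lemma}\label{Lem:SingConic}
Assume that the divisor $\{\alpha=0\}$ is smooth, and that $d\alpha$ and $d\beta$ are linearly independent at each common zero of $\alpha$ and $\beta$. Then the singular points of $Z(\alpha,\beta)$ are the points $[x:y:z]=[0:0:1]$ lying over the singular points of the divisor $\{\beta=0\}$.
\end{lemma}

\begin{proof}
In local trivialisations, the singular locus is given by
\[x=\alpha y=\beta z=0,\qquad y^2d\alpha+z^2d\beta=0.\]
If $\alpha=\beta=0$, the last equation gives $y=z=0$, which is impossible. If $\alpha=0$ and $\beta\neq0$, then $z=0$ and $y^2d\alpha=0$, which is again impossible. If $\alpha\neq0$, the equations are equivalent to $x=y=0$ and $\beta=0$, $d\beta=0$.
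\end{proof}

We now fix a smooth conic $Q=\{q=0\}\subset\p^2$ and an even integer $n\ge10$. Let
\[B\subset H^0(\p^2,\OO(1))^n\]
be the open set of tuples $b=(\ell_1,\ldots,\ell_n)$ of non-zero linear forms such that $\{\ell_1\cdots\ell_n=0\}$ meets $Q$ in $2n$ distinct points. The lines $D_i=\{\ell_i=0\}$ are then distinct and transverse to $Q$, and no two of them meet on $Q$. The threefolds
\[Y_b=Z(q,\ell_1\cdots\ell_n)\]
are the fibres of a morphism $\pi\colon\mathcal{Y}\to B$ as in Section~\ref{Sec:Resolution}.

\subsection{Concurrent lines}
We choose a point $o\in\p^2\setminus Q$ and $n$ distinct lines through $o$, none of them tangent to $Q$. This gives a point $b_0\in B$.

\begin{lemma}\label{Lem:Concurrent}
The following hold:
\begin{enumerate}
\item\label{Conc1} The threefold $Y_{b_0}$ has exactly one singular point, and it is a split point of $\pi$.
\item\label{Conc2} The threefold $Y_{b_0}$ is rational.
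\end{enumerate}
\end{lemma}

\begin{proof}
We use an affine chart of $\p^2$ with coordinates $u,v$ centred at $o$, and view $q$ and the $\ell_i$ as polynomials in $u,v$.

\ref{Conc1}: By Lemma~\ref{Lem:SingConic}, the only singular point is the point $p=[0:0:1]$ over $o$. In the chart $z=1$, the variety $\mathcal{Y}$ is a hypersurface in $\A^4\times B$, where $\A^4$ has coordinates $u,v,x,y$. Since $q(o)\neq0$, there is a square root $g$ of $q$ on an \'etale neighbourhood of $p$. There, the equation reads
\[(x-gy)(x+gy)=\ell_1\cdots\ell_n.\]
All the factors vanish at $p$. On the fibre over $b_0$, the differentials of $x\pm gy$ at $p$ span $\C\,dx\oplus\C\,dy$, and each $d\ell_i$ is a non-zero element of $W=\C\,du\oplus\C\,dv$.

\ref{Conc2}: At $b_0$, the product $\ell_1\cdots\ell_n$ is homogeneous of degree $n$ in $u,v$. Setting $u=sv$, we can write it as $v^n\phi(s)$ with $\phi\in\C[s]\setminus\{0\}$. In the chart $y=1$, we set $z'=v^{n/2}z$. The function field of $Y_{b_0}$ is then that of the affine surface
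\[x^2=q(sv,v)+\phi(s)z'^2\]
over the field $\C(s)$, in the variables $x,v,z'$. This is an irreducible quadric, with the smooth $\C(s)$-point $(\sqrt{q(0,0)},0,0)$. Projecting from this point shows that the quadric is rational over $\C(s)$. Hence $Y_{b_0}$ is rational over $\C$.
\end{proof}

\subsection{Lines in general position and the proof of Theorem~\ref{Thm:Rigid}}
We denote by $U\subset B$ the dense open set where no three of the lines have a common point.

\begin{lemma}\label{Lem:General}
For each $b\in U$, the following hold:
\begin{enumerate}
\item\label{Gen1} The threefold $Y_b$ is birational to a birationally rigid standard conic bundle.
\item\label{Gen2} The threefold $Y_b$ is not ruled.
\end{enumerate}
\end{lemma}

\begin{proof}
\ref{Gen1}: Let $\eta\colon S\to\p^2$ be the blow-up of the $\binom n2$ points $D_i\cap D_j$. We denote by $H$ the pull-back of a line, by $E$ the sum of the exceptional curves, and by $\widetilde Q$ and $\widetilde D_i$ the strict transforms of $Q$ and $D_i$. The curves $\widetilde D_i$ are pairwise disjoint, and each of them meets $\widetilde Q$ transversally in two points. We have
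\[\eta^*(\ell_1\cdots\ell_n)=\varepsilon^2\beta,\]
where $\varepsilon$ is a section with divisor $E$ and $\beta$ is a section with divisor $\sum\widetilde D_i\sim nH-2E$. As no blown-up point lies on $Q$, the section $\alpha=\eta^*q$ has divisor $\widetilde Q\sim2H$.

Let $Z=Z(\alpha,\beta)$. Taking $\varepsilon z$ as a new coordinate shows that $Y_b$ is birational to $Z$. By Lemma~\ref{Lem:SingConic}, the threefold $Z$ is smooth, and the discriminant of $Z\to S$ is
\[\Delta=\widetilde Q+\sum_{i=1}^n\widetilde D_i.\]

We check that $Z\to S$ is standard. By flatness, it suffices to see that the fibre over the generic point of each component of $\Delta$ is irreducible. Over $\widetilde D_i$, this fibre is $x^2=\alpha y^2$, and $\alpha$ has two simple zeros on $\widetilde D_i$. Over $\widetilde Q$, it is $x^2=\beta z^2$, and $\beta$ has $2n$ simple zeros on $\widetilde Q$. In neither case is the coefficient a square in the function field of the curve, so the fibres are irreducible.

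Since $K_S\sim-3H+E$, we find
\[4K_S+\Delta\sim(-12H+4E)+2H+(nH-2E)=(n-10)H+2E.\]
This divisor is effective because $n\ge10$. By Theorem~\ref{Thm:Sarkisov}, the conic bundle $Z\to S$ is birationally rigid.

\ref{Gen2}: Suppose that $Z$ is birational to $S'\times\p^1$, where $S'$ is a smooth projective surface. The projection $S'\times\p^1\to S'$ is a Mori fibre space. By \ref{Gen1}, the generic fibre of $Z\to S$ is then isomorphic to the projective line. So the equation
\[x^2=qy^2+\ell_1\cdots\ell_nz^2\]
has a non-zero solution in $\C(u,v)$, where we use an affine chart that meets $D_1$. We scale this solution so that $x,y,z$ lie in the local ring of the generic point of $D_1$ and are not all divisible by the uniformiser $\ell_1$. As $q$ is not a square in $\C(D_1)$, both $x$ and $y$ are divisible by $\ell_1$. Then $\ell_1^2$ divides $\ell_1\cdots\ell_nz^2$, so $\ell_1$ divides $z$, a contradiction.
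\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Rigid}]
By Lemma~\ref{Lem:Concurrent}\ref{Conc1}, we can apply Corollary~\ref{Cor:Curve} to $b_0$ and $U$. This gives a smooth proper morphism $X\to C$. Its fibre $X_{c_0}$ is birational to $Y_{b_0}$, and each other fibre is birational to some $Y_b$ with $b\in U$.

Assertion~\ref{B1} follows from Lemma~\ref{Lem:Concurrent}\ref{Conc2}. Assertion~\ref{B2} and the first part of~\ref{B3} follow from Lemma~\ref{Lem:General}. For the second part of~\ref{B3}, we use that a variety with a faithful birational action of a non-trivial connected linear algebraic group is ruled \cite{Mat63}.
\end{proof}

\begin{remark}\label{Rem:ConicNotScheme}
For $b\in U$, the complement in $Y_b$ of the fibres over the points $D_i\cap D_j$ is isomorphic to the complement in $Z$ of the preimage of $E$. As $Z\to S$ is standard, $\Pic(Z)\otimes\Q$ is generated by $K_Z$, $H$ and the components of $E$. So every Weil divisor on $Y_b$ is $\Q$-linearly equivalent to a combination of the Cartier divisors $K_{Y_b}$ and $H$. By Lemma~\ref{Lem:NotScheme}, the fibres $X_c$ with $c\ne c_0$ are again not schemes.
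\end{remark}

\begin{thebibliography}{CKPZ26}

\bibitem[Art70]{Art70}
M.~Artin, \emph{Algebraization of formal moduli. II. Existence of modifications}, Ann. of Math. (2) \textbf{91} (1970), 88--135.

\bibitem[Art74]{Art74}
M.~Artin, \emph{Algebraic construction of Brieskorn's resolutions}, J. Algebra \textbf{29} (1974), 330--348.

\bibitem[Ati58]{Ati58}
M.~F. Atiyah, \emph{On analytic surfaces with double points}, Proc. Roy. Soc. London Ser. A \textbf{247} (1958), 237--244.

\bibitem[BCSS85]{BCSS85}
A.~Beauville, J.-L. Colliot-Th\'el\`ene, J.-J. Sansuc and P.~Swinnerton-Dyer, \emph{Vari\'et\'es stablement rationnelles non rationnelles}, Ann. of Math. (2) \textbf{121} (1985), 283--318.

\bibitem[Bri66]{Bri66}
E.~Brieskorn, \emph{\"Uber die Aufl\"osung gewisser Singularit\"aten von holomorphen Abbildungen}, Math. Ann. \textbf{166} (1966), 76--102.

\bibitem[Cam91]{Cam91}
F.~Campana, \emph{The class $\mathcal{C}$ is not stable by small deformations}, Math. Ann. \textbf{290} (1991), 19--30.

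\bibitem[CKPZ26]{CKPZ26}
L.~F. Cavenaghi, L.~Katzarkov, D.~Pomerleano and Z.~Zhang, \emph{An atomic approach to Shokurov's conic-bundle conjecture}, arXiv:2610.41174.

\bibitem[Cle83]{Cle83}
C.~H. Clemens, \emph{Double solids}, Adv. Math. \textbf{47} (1983), 107--230.

\bibitem[Cor00]{Cor00}
A.~Corti, \emph{Singularities of linear systems and $3$-fold birational geometry}, in: Explicit birational geometry of $3$-folds, London Math. Soc. Lecture Note Ser. \textbf{281}, Cambridge Univ. Press, 2000, 259--312.

\bibitem[CPS19]{CPS19}
I.~Cheltsov, V.~Przyjalkowski and C.~Shramov, \emph{Which quartic double solids are rational?}, J. Algebraic Geom. \textbf{28} (2019), 201--243.

\bibitem[dFF13]{dFF13}
T.~de Fernex and D.~Fusi, \emph{Rationality in families of threefolds}, Rend. Circ. Mat. Palermo \textbf{62} (2013), 127--135.

\bibitem[Fri86]{Fri86}
R.~Friedman, \emph{Simultaneous resolution of threefold double points}, Math. Ann. \textbf{274} (1986), 671--689.

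\bibitem[HKT23]{HKT23}
B.~Hassett, A.~Kresch and Y.~Tschinkel, \emph{Stable rationality in smooth families of threefolds}, Duke Math. J. \textbf{172} (2023), 1145--1172.

\bibitem[HPT18]{HPT18}
B.~Hassett, A.~Pirutka and Y.~Tschinkel, \emph{Stable rationality of quadric surface bundles over surfaces}, Acta Math. \textbf{220} (2018), 341--365.

\bibitem[Kat91]{Kat91}
S.~Katz, \emph{Small resolutions of Gorenstein threefold singularities}, in: Algebraic geometry: Sundance 1988, Contemp. Math. \textbf{116}, Amer. Math. Soc., 1991, 61--70.

\bibitem[KKPY25]{KKPY25}
L.~Katzarkov, M.~Kontsevich, T.~Pantev and T.~Y. Yu, \emph{Birational invariants from Hodge structures and quantum multiplication}, arXiv:2508.05105.

\bibitem[KT19]{KT19}
M.~Kontsevich and Y.~Tschinkel, \emph{Specialization of birational types}, Invent. Math. \textbf{217} (2019), 415--432.

\bibitem[LP92]{LP92}
C.~LeBrun and Y.~S. Poon, \emph{Twistors, K\"ahler manifolds, and bimeromorphic geometry. II}, J. Amer. Math. Soc. \textbf{5} (1992), 317--325.

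\bibitem[Mat63]{Mat63}
H.~Matsumura, \emph{On algebraic groups of birational transformations}, Atti Accad. Naz. Lincei Rend. Cl. Sci. Fis. Mat. Nat. (8) \textbf{34} (1963), 151--155.

\bibitem[NS19]{NS19}
J.~Nicaise and E.~Shinder, \emph{The motivic nearby fiber and degeneration of stable rationality}, Invent. Math. \textbf{217} (2019), 377--413.

\bibitem[Pro18]{Pro18}
Yu.~G. Prokhorov, \emph{The rationality problem for conic bundles}, Russian Math. Surveys \textbf{73} (2018), 375--456.

\bibitem[Sar80]{Sar80}
V.~G. Sarkisov, \emph{Birational automorphisms of conic bundles}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{44} (1980), 918--945.

\bibitem[Sar82]{Sar82}
V.~G. Sarkisov, \emph{On conic bundle structures}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{46} (1982), 371--408.

\bibitem[Tim82]{Tim82}
K.~Timmerscheidt, \emph{On deformations of threedimensional rational manifolds}, Math. Ann. \textbf{258} (1982), 267--275.

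\bibitem[Voi15]{Voi15}
C.~Voisin, \emph{Unirational threefolds with no universal codimension $2$ cycle}, Invent. Math. \textbf{201} (2015), 207--237.

\end{thebibliography}

\end{document}
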